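\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\df}{df}
\DeclareMathOperator{\grk}{grk}
\newcommand{\un}{\underline}
\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\NM}{\mathbb{N}}
\newcommand{\RM}{\mathbb{R}}
\newcommand{\He}{\mathrm{H}}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Cb}{\overline{\mathcal{C}}}
\newcommand{\TL}{\mathcal{TL}}
\newcommand{\LL}{\mathbb{LL}}

\title{The Hecke category with unequal parameters}
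\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Coxeter systems, weight functions and characteristics for which the Hecke algebra with unequal parameters has a monoidal categorification obeying Soergel's categorification theorem and Hom formula. One exists for every irreducible finite or affine Weyl group and all positive parameters, in characteristic $2$ or $3$. It follows that the generic Hecke algebras of these groups have bar-invariant bases with nonnegative structure constants. The construction uses localization to a groupoid, and the obstruction comes from Jones-Wenzl projectors.
\end{abstract}

\maketitle

\section{Introduction}

The Hecke algebra of a Coxeter system has one parameter for each conjugacy class of simple reflections. When the parameters are equal, it is the split Grothendieck ring of the Hecke category \cite{Soe,EW,Abe}. This accounts for the positivity of the Kazhdan-Lusztig basis \cite{EWHodge}, and it is the source of the $p$-canonical basis \cite{JW}. Unequal parameters occur throughout the representation theory of finite and $p$-adic groups (see \cite{Lus,Bon}), and it is a long-standing problem to find a Hecke category for them.

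The known approaches treat special parameters, and recover the Hecke algebra by taking traces of an automorphism. Lusztig \cite[Chapter 16]{Lus} treated the quasi-split parameters, which come from folding a Coxeter graph, and Elias \cite{EFold} studied folding for Soergel bimodules. Lusztig also proposed a description by perverse sheaves for the parameters attached to unipotent cuspidal representations \cite{LusNS}; see \cite{LSY} for recent related work on Schur algebras. In another direction, Lacabanne, Naisse and Vaz \cite{LNV} categorified the blob algebra, a quotient of the two-parameter Hecke algebra of type $B$, using dg-algebras. To our knowledge, no analog of Soergel's categorification theorem was available for general parameters in types $B_n$, $F_4$, $G_2$ or their affine versions.

In this paper we decide exactly when such an analog exists. The natural first attempt is to give the simple root $\alpha_s$ degree $2L(s)$, where $L$ is the weight function. For the formula $s(\alpha_t) = \alpha_t - a_{st}\alpha_s$ to be homogeneous, one needs $a_{st}=0$ whenever $L(s) \ne L(t)$. But then $s$ and $t$ act by commuting operators, and Soergel bimodules lose all record of the order $m_{st}$ of $st$.

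The way out is the key idea of Elias and Williamson's localized calculus \cite{EWLoc}. One describes morphisms by matrices over a groupoid whose objects are the elements of $W$. The groupoid keeps $st$ and $ts$ apart, however degenerate the action may be. What remains is an arithmetic condition, needed for the $2m_{st}$-valent vertex to exist. It is compatible with $a_{st}=0$ when $m_{st}/2$ is a power of the characteristic, and in that case we show that the Hecke category has one grading for each parameter. We then prove that no other construction can do better.

\subsection{Unequal parameters}

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $\Gamma$ be a totally ordered abelian group. A \emph{weight function} is a map $L \colon S \to \Gamma_{>0}$ with $L(s)=L(t)$ whenever $m_{st}$ is odd. Write $v^\gamma$ for the basis elements of $\ZM[\Gamma]$, and put $v_s = v^{L(s)}$. The Hecke algebra $\He$ is the $\ZM[\Gamma]$-algebra generated by the $H_s$, subject to the braid relations and
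\[ (H_s + v_s)(H_s - v_s^{-1}) = 0. \]
Let $(-,-)$ be the bilinear form for which the standard basis $\{H_w\}$ is orthonormal. The bar involution sends $v^\gamma$ to $v^{-\gamma}$ and fixes $b_s := H_s+v_s$.

The usual choice is $\Gamma=\ZM$. For the \emph{generic} weight function, $\Gamma$ is the free abelian group on the conjugacy classes of simple reflections, ordered lexicographically, and $L(s)$ is the class of $s$. Every Hecke algebra of $W$ is a specialization of the generic one.

\subsection{Hecke categories and the main theorem}

By a \emph{graded monoidal category} over a field $\Bbbk$ we mean an additive $\Bbbk$-linear monoidal category $\CC$ whose morphism spaces $\Hom^\bullet$ are $\Gamma$-graded, compatibly with composition and tensor product, and in which every object $B$ has shifts $v^\gamma B$. Our convention is that $\Hom^\bullet(B',v^\gamma B)$ is $\Hom^\bullet(B',B)$ with degrees raised by $\gamma$. Isomorphisms, summands and idempotents are understood to have degree zero. The split Grothendieck ring $[\CC]$ is a $\ZM[\Gamma]$-algebra. The commutative ring $R = \End^\bullet(\one)$ acts on morphisms by tensor product on the left.

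The following definition lists the conclusions of Soergel's theory, with unequal parameters allowed. It does not ask that $R$ be a polynomial ring, or that $W$ act on anything.

\begin{defn} \label{defn:hecke}
A \emph{Hecke category} for $(W,L)$ over $\Bbbk$ is a Karoubian graded monoidal category $\CC$, together with an isomorphism of $\ZM[\Gamma]$-algebras $\ch \colon [\CC] \to \He$, with the following properties.
\begin{itemize}
\item[(H1)] The graded pieces of $R$ are finite-dimensional, $R^0=\Bbbk$, and $R^\gamma=0$ for $\gamma<0$. Each $\Hom^\bullet(B,B')$ is a free $R$-module of graded rank $(\overline{\ch B},\ch B')$.
\item[(H2)] Up to shift and isomorphism, the indecomposable objects are $B_w$ for $w \in W$, where $\ch B_w$ is bar-invariant and lies in $H_w + \sum_{y<w} \NM[\Gamma] H_y$.
\item[(H3)] For $s \in S$ we have $\ch B_s = b_s$, and $B_s$ is its own monoidal dual.
\end{itemize}
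\end{defn}

\begin{thm} \label{thm:main}
Let $\Bbbk$ be an algebraically closed field. Let $p$ be its characteristic if this is positive, and let $p=1$ otherwise. There is a Hecke category for $(W,L)$ over $\Bbbk$ if and only if
\begin{equation} \label{eq:cond}
m_{st} \in \{\infty,\ 2,\ 2p,\ 2p^2,\ \dots\} \quad \text{whenever } L(s) \ne L(t).
\end{equation}
\end{thm}

For example, suppose that the parameters are not all equal. In types $B_n$, $F_4$, $\widetilde B_n$, $\widetilde C_n$ and $\widetilde F_4$ a Hecke category exists precisely in characteristic $2$. In types $G_2$ and $\widetilde G_2$ one exists precisely in characteristic $3$. In type $I_2(12)$ there is none.

\begin{cor} \label{cor:positive}
Let $W$ be a finite or affine Weyl group. The generic Hecke algebra of $W$ has a bar-invariant basis $\{d_w\}$ such that $d_s=b_s$ for $s \in S$, and
\[ d_w \in H_w + \sum_{y<w} \NM[\Gamma] H_y, \qquad d_x d_y \in \sum_{z} \NM[\Gamma]\, d_z. \]
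\end{cor}

\begin{remark}
With unequal parameters, Kazhdan-Lusztig polynomials have negative coefficients already in type $B_2$ (see Example \ref{ex:B2}). So the indecomposable objects cannot give the Kazhdan-Lusztig basis. One should regard $\{d_w\}$ as a $p$-canonical basis in several variables.
\end{remark}

\begin{remark}
Several ingredients are due to others. The realization with $m_{st}=4$ and $a_{st}=a_{ts}=0$ in characteristic $2$ appears in \cite[\S 6.10]{EWLoc}, as a non-faithful example with a rotatable Jones-Wenzl projector. The general condition on realizations is due to Abe \cite{Abe3} and Hazi \cite{Hazi}. We quote the double leaves theorem from \cite{Abe}, and the functor $\Sigma$ of \S\ref{subsec:twocolor} is modeled on that of Elias \cite{EDC}. What is new here is the additional gradings, their decategorification, and the converse.
\end{remark}

\begin{remark}
The negative half of Theorem \ref{thm:main} concerns Definition \ref{defn:hecke}. It says nothing about weighted Grothendieck groups as in \cite{EFold}, or about categories whose interchange law is twisted by signs.
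\end{remark}

\subsection{Organization of the paper}

Assuming \eqref{eq:cond}, we define a category in \S\ref{sec:defn} and verify the axioms in \S\ref{sec:check}. In \S\ref{sec:JW}, which is independent of those two sections, we show that the axioms force \eqref{eq:cond}. In \S\ref{sec:basis} we prove Corollary \ref{cor:positive} and show that the resulting basis does not depend on the parameters.

\section{Definition of the category} \label{sec:defn}

In this section and the next, $\Bbbk$ is algebraically closed and \eqref{eq:cond} holds.

\subsection{The realization}

Let $\overline{\ZM} \subset \mathbb{C}$ be the ring of algebraic integers, and choose a ring homomorphism $\theta \colon \overline{\ZM} \to \Bbbk$. For $s,t \in S$ put
\[ a_{st} = \begin{cases} \theta(-2\cos(\pi/m_{st})) & \text{if } m_{st}<\infty, \\ 0 & \text{if } m_{st}=\infty. \end{cases} \]
In particular $a_{ss}=2$. Let $V$ be the vector space with basis $\{\alpha_s,\varpi_s\}_{s \in S}$. Define $\alpha_s^\vee \in V^*$ and an operator $s$ on $V$ by
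\begin{equation} \label{eq:action}
\alpha_s^\vee(\alpha_t) = a_{st}, \qquad \alpha_s^\vee(\varpi_t) = \delta_{st}, \qquad s(f) = f - \alpha_s^\vee(f)\alpha_s.
\end{equation}
Let $R$ be the symmetric algebra of $V$, graded by
\[ \deg \alpha_s = \deg \varpi_s = 2L(s). \]
Its graded pieces are finite-dimensional, since there are finitely many generators and they have positive degree.

\begin{lem} \label{lem:realization}
The following hold.
\begin{enumerate}
\item The formulas \eqref{eq:action} define an action of $W$ on $V$.
\item If $s \ne t$ and $m=m_{st}<\infty$, then the quantum binomial coefficients ${m \brack i}$ with $0<i<m$ vanish at $[2]=-a_{st}$.
\item If $L(s) \ne L(t)$ then $a_{st}=0$. Consequently $W$ preserves the grading of $R$.
\end{enumerate}
\end{lem}

\begin{proof}
The first two claims are polynomial identities in the $a_{st}$, so we may check them over $\mathbb{C}$, before applying $\theta$. There $V$ is the direct sum of $\ker \alpha_s^\vee \cap \ker \alpha_t^\vee$ and the span of $\alpha_s$ and $\alpha_t$. The operator $st$ is trivial on the first summand and is a rotation of order $m$ on the second, which gives (1). We have $[i] = \sin(i\pi/m)/\sin(\pi/m)$. This is zero for $i=m$ and nonzero for $0<i<m$, which gives (2).

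For (3) we may assume that $m=2p^r$. Let $q = \theta(e^{\pi\sqrt{-1}/m})$. Then
\[ (q^2+1)^{p^r} = q^{m}+1 = 0, \]
so $a_{st} = -q-q^{-1}=0$.
\end{proof}

\subsection{Objects and their localizations}

For $s \in S$ let $B_s = v_s^{-1} R \ot_{R^s} R$, so that $1 \ot 1$ has degree $-L(s)$. For an expression $\un{w}=(s_1,\dots,s_d)$ put
\[ B_{\un w} = B_{s_1} \ot_R \dots \ot_R B_{s_d}, \qquad b_{\un w} = b_{s_1}\cdots b_{s_d}. \]
A \emph{subexpression} $\un e \subset \un w$ is an element of $\{0,1\}^d$, and its \emph{endpoint} is $\un w^{\un e} = s_1^{e_1}\cdots s_d^{e_d} \in W$.

Let $Q$ be the fraction field of $R$, and let $R' \subset Q$ be obtained from $R$ by inverting all $w(\alpha_s)$. These elements are nonzero and homogeneous, so $R'$ is graded. Write $R'_x$ for $R'$ with its right action twisted by $x \in W$. Since $R = R^s \oplus R^s\varpi_s$ and $\varpi_s - s(\varpi_s) = \alpha_s$, the homogeneous map $f \ot g \mapsto (fg, f s(g))$ induces an isomorphism $B_s \ot_R R' \cong R' \oplus R'_s$. Taking tensor products gives a decomposition into graded summands
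\begin{equation} \label{eq:decomp}
B_{\un w} \ot_R R' = \bigoplus_{\un e \subset \un w} R'_{\un w^{\un e}},
\end{equation}
in which we suppress the shifts.

The \emph{$Q$-groupoid} $\Omega_Q W$ of \cite[\S 1.1]{EWLoc} has an object $r_x$ for each $x \in W$, with $r_xr_y=r_{xy}$. One has $\End(r_x)=Q$, and $\Hom(r_x,r_y)=0$ for $x \ne y$. We put $\Lambda(B_{\un w}) = \bigoplus_{\un e} r_{\un w^{\un e}}$, an object of its additive envelope.

\subsection{Morphisms}

By \eqref{eq:decomp}, a bimodule map $\phi \colon B_{\un x} \to B_{\un w}$ has a matrix $(\phi_{\un e}^{\un f})$ with entries in $Q$. We call $\phi$ \emph{admissible} if this matrix is a morphism $\Lambda(B_{\un x}) \to \Lambda(B_{\un w})$, that is, if
\[ \phi_{\un e}^{\un f} = 0 \quad \text{unless} \quad \un x^{\un e} = \un w^{\un f} \text{ in } W. \]
Admissible maps are closed under composition and tensor product. We write $\Hom^\bullet(B_{\un x},B_{\un w})$ for the left $R$-module of admissible maps. These are the morphisms of Abe's category \cite{Abe}.

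\begin{remark}
If $L(s) \ne L(t)$ then $B_sB_t$ and $B_tB_s$ are isomorphic as bimodules. When $m_{st}>2$ no such isomorphism is admissible, because $r_{st}$ occurs in only one of the two localizations. Thus the groupoid is essential here.
\end{remark}

\begin{lem} \label{lem:graded}
The module $\Hom^\bullet(B_{\un x},B_{\un w})$ is $\Gamma$-graded.
\end{lem}

\begin{proof}
As $B_{\un x}$ is finitely generated, every bimodule map out of it is a finite sum of homogeneous maps. The summands in \eqref{eq:decomp} are graded. So if a matrix entry of $\phi$ vanishes, then the same entry vanishes for each homogeneous component of $\phi$.
\end{proof}

\begin{defn}
Let $\HC_L$ be the category obtained from the objects $B_{\un w}$ and the graded spaces of admissible maps by adjoining shifts, finite direct sums, and images of degree zero idempotents.
\end{defn}

This is a graded monoidal category with $\End^\bullet(\one)=R$. Taking matrices defines a faithful $R$-linear functor $\Lambda$ from $\HC_L$ to the additive envelope of $\Omega_Q W$.

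\subsection{Double leaves}

Let $\partial_s(g) = (g-s(g))/\alpha_s$. The object $B_s$ is a Frobenius algebra under the admissible maps
\begin{align*}
\eta &\colon 1 \mapsto \varpi_s \ot 1 - 1 \ot s(\varpi_s), & \mu &\colon f \ot g \ot h \mapsto f\partial_s(g) \ot h,\\
\epsilon &\colon f \ot g \mapsto fg, & \delta &\colon f \ot g \mapsto f \ot 1 \ot g.
\end{align*}
The dots $\eta,\epsilon$ have degree $L(s)$, and the trivalent vertices $\mu,\delta$ have degree $-L(s)$.

Fix a reduced expression $\un y$ for each $y \in W$. We recall Libedinsky's light leaves \cite{Lib}, in the form of \cite[\S 6]{EW}. Let $\un e \subset \un w$, and let $y_i$ be the endpoint of its first $i$ terms. Step $i$ has type $Ue_i$ if $y_{i-1}s_i>y_{i-1}$, and type $De_i$ otherwise. The light leaf of $\un e$ is a morphism $B_{\un w} \to B_{\un y}$, where $y$ is the endpoint. It is built one step at a time from $2m$-valent vertices and, in color $s_i$, the morphism
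\begin{equation} \label{eq:steps}
\mathrm{id} \ \text{ for } U1, \qquad \epsilon \ \text{ for } U0, \qquad \mu \ \text{ for } D0, \qquad \epsilon\mu \ \text{ for } D1.
\end{equation}
Suppose that $\un e \subset \un x$ and $\un f \subset \un w$ have the same endpoint $y$. The \emph{double leaf} $\LL_{\un e}^{\un f} \colon B_{\un x} \to B_{\un y} \to B_{\un w}$ is the light leaf of $\un e$, followed by the light leaf of $\un f$ turned upside down.

The next theorem uses the ordinary $\ZM$-grading, in which $V$ has degree $2$. It does not require the action of $W$ to be faithful.

\begin{thm}[Abe \cite{Abe,Abe3}] \label{thm:abe}
Consider a realization of $(W,S)$ over a field, with all $\alpha_s$ and $\alpha_s^\vee$ nonzero. Suppose that for each pair $s \ne t$ with $m=m_{st}<\infty$, the two-colored quantum binomial coefficients ${m \brack i}_s$ and ${m \brack i}_t$ vanish for $0<i<m$.
\begin{enumerate}
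\item For each such pair there is an admissible map $B_sB_t\cdots \to B_tB_s\cdots$ (with $m$ factors on each side), of ordinary degree zero, sending $1 \ot \dots \ot 1$ to $1 \ot \dots \ot 1$.
\item Using any such maps as $2m$-valent vertices, the double leaves form a basis of $\Hom^\bullet(B_{\un x},B_{\un w})$ over $R$.
\end{enumerate}
\end{thm}

Since $a_{st}=a_{ts}$, our two-colored binomial coefficients are the usual quantum ones. So Theorem \ref{thm:abe} applies by Lemma \ref{lem:realization}. Define the \emph{defect} of $\un e$ to be
\[ \df(\un e) = \sum_{i \text{ of type } U0} L(s_i) \ - \sum_{i \text{ of type } D0} L(s_i) \ \in \Gamma. \]

\begin{prop} \label{prop:degrees}
The $2m$-valent vertices may be chosen to have degree $0 \in \Gamma$. Then $\LL_{\un e}^{\un f}$ is homogeneous of degree $\df(\un e)+\df(\un f)$.
\end{prop}

\begin{proof}
The two gradings combine to a grading by $\ZM \times \Gamma$, to which the proof of Lemma \ref{lem:graded} applies. The two alternating words of length $m$ have the same total weight, because $L(s)=L(t)$ if $m$ is odd. Hence the two elements $1 \ot \dots \ot 1$ have the same degree, and we may replace the map in Theorem \ref{thm:abe}(1) by its component of degree $(0,0)$. The morphisms in \eqref{eq:steps} have degrees $0$, $L(s_i)$, $-L(s_i)$ and $0$, and so do their upside-down versions.
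\end{proof}

\begin{remark}
The homogeneity of the $2m$-valent vertex can also be seen from its matrix, computed in \cite[\S 2.6]{EWLoc}. Each nonzero entry is a quotient of two products of $m$ roots, and the two products have the same degree in $\Gamma$. We work with admissible maps rather than diagrams so as to allow parabolic subgroups of type $H_3$.
\end{remark}

\section{Checking the axioms} \label{sec:check}

By Theorem \ref{thm:abe}, the degree zero morphism spaces of $\HC_L$ are finite-dimensional, so $\HC_L$ is Krull-Schmidt. By the graded Nakayama lemma, a graded summand of a graded free $R$-module of finite rank is free. In particular, all morphism spaces in $\HC_L$ are graded free. The arguments below adapt those of \cite[\S 6]{EW}.

\subsection{Characters}

Let $x \in W$, with its fixed reduced expression $\un x$. The object $r_x$ occurs exactly once in $\Lambda(B_{\un x})$, for the subexpression $(1,\dots,1)$. For $B \in \HC_L$, let $N_x(B)$ be the quotient of $\Hom^\bullet(B_{\un x},B)$ by the submodule of maps whose localization vanishes on $r_x$. That submodule is graded, as in Lemma \ref{lem:graded}. Thus $N_x$ is an additive functor to graded $R$-modules.

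\begin{lem} \label{lem:N}
The double leaves $\LL_{(1,\dots,1)}^{\un f}$ with $\un w^{\un f}=x$ give a basis of $N_x(B_{\un w})$. All other double leaves are zero in $N_x(B_{\un w})$.
\end{lem}

\begin{proof}
The other double leaves factor through some $B_{\un y}$ with $y<x$, so they vanish on $r_x$. As $\Lambda$ is faithful, the localizations of all the double leaves are linearly independent over $Q$. By counting, they form a basis of $\Hom(\Lambda(B_{\un x}),\Lambda(B_{\un w}))$. Hence the restrictions of the $\LL_{(1,\dots,1)}^{\un f}$ to $r_x$ span $\Hom(r_x,\Lambda(B_{\un w}))$. Their number is the dimension of this space, so they are linearly independent.
\end{proof}

It follows that $N_x(B)$ is graded free for every $B$. Define a $\ZM[\Gamma]$-linear map
\[ \ch \colon [\HC_L] \to \He, \qquad \ch B = \sum_{x \in W} (\grk N_x(B))\, H_x, \]
where $\grk$ is the graded rank. In $\He$ we have
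\begin{equation} \label{eq:mult}
H_x b_s = \begin{cases} H_{xs} + v_s H_x & \text{if } xs>x, \\ H_{xs} + v_s^{-1} H_x & \text{if } xs<x. \end{cases}
\end{equation}
By Lemma \ref{lem:N}, Proposition \ref{prop:degrees} and \eqref{eq:mult},
\begin{equation} \label{eq:deodhar}
\ch B_{\un w} = \sum_{\un e \subset \un w} v^{\df(\un e)} H_{\un w^{\un e}} = b_{\un w}.
\end{equation}

\subsection{Indecomposable objects}

For $y \in W$, decompose $B_{\un y}$ into indecomposables. Since $N_y(B_{\un y}) \cong R$, exactly one summand has $N_y \ne 0$. Call it $B_y$. By \eqref{eq:deodhar},
\begin{equation} \label{eq:tri}
\ch B_y \in H_y + \sum_{z<y}\NM[\Gamma]H_z.
\end{equation}
For $y=s$ this agrees with the earlier notation: by Proposition \ref{prop:degrees}, the degree zero endomorphisms of $B_s$ are scalars.

\begin{lem} \label{lem:indec}
Every indecomposable object $B$ of $\HC_L$ is isomorphic to a shift of some $B_y$.
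\end{lem}

\begin{proof}
Up to shift, $B$ is the image of an idempotent $e$ of some $B_{\un w}$. Expand $e$ in double leaves with homogeneous coefficients, and multiply on both sides by $e$. This writes $\mathrm{id}_B$ as a sum of degree zero maps, each factoring through a shift of some $B_{\un y}$. The ring $\End^0(B)$ is local, so one of these maps is invertible. Thus $B$ is, up to shift, a summand of the corresponding $B_{\un y}$.

Choose $y$ minimal with this property, and repeat the argument with $\un w = \un y$. Suppose that $N_y(B)=0$. Then $e$ is zero in $N_y(B_{\un y})$. By Lemma \ref{lem:N}, its expansion involves only double leaves with endpoint less than $y$, contrary to minimality. So $N_y(B) \ne 0$, and the Krull-Schmidt theorem identifies $B$ with a shift of $B_y$.
\end{proof}

\subsection{The Hom formula and duality}

\begin{prop} \label{prop:exists}
The category $\HC_L$ is a Hecke category for $(W,L)$.
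\end{prop}

\begin{proof}
By Lemma \ref{lem:indec} and \eqref{eq:tri}, the map $\ch$ is bijective. The $b_{\un w}$ span $\He$, so the classes of the $B_{\un w}$ span $[\HC_L]$. By \eqref{eq:deodhar}, $\ch$ is multiplicative on these classes, and so it is an isomorphism of algebras.

Both sides of the rank formula in (H1) are antilinear in $[B]$ and linear in $[B']$. For $B=B_{\un x}$ and $B'=B_{\un w}$, both equal $\sum v^{\df(\un e)+\df(\un f)}$, summed over pairs of subexpressions with the same endpoint. This proves (H1). The cup $\delta\eta$ and the cap $\epsilon\mu$ have degree zero and make $B_s$ its own dual, which proves (H3).

It remains to see that $\ch B_y$ is bar-invariant. Taking monoidal duals is a contravariant equivalence of $\HC_L$ which reverses expressions and inverts shifts. Exchanging the left and right actions of $R$ is a covariant equivalence which reverses expressions; it preserves admissibility because it inverts all endpoints. The composite fixes each $B_{\un w}$ and inverts shifts, so it induces the bar involution on $\He$. Hence $\overline{\ch B_y}$ is the character of an indecomposable object. Its leading term is $H_y$, so this object is $B_y$.
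\end{proof}

\section{Jones-Wenzl projectors and the obstruction} \label{sec:JW}

Now let $\CC$ be any Hecke category for $(W,L)$ over any field $\Bbbk$. By (H1) it is Krull-Schmidt. We will prove \eqref{eq:cond}. The plan is to map the Temperley-Lieb category with circle value zero to a quotient of $\CC$. If \eqref{eq:cond} fails, some Jones-Wenzl projector will have an image containing a summand with negative multiplicity.

\subsection{One color}

\begin{lem} \label{lem:frob}
Each $B_s$ is a Frobenius algebra in $\CC$, with unit $\eta_s$ and counit $\epsilon_s$ of degree $L(s)$, and product $\mu_s$ and coproduct $\delta_s$ of degree $-L(s)$. The $R$-module $\Hom^\bullet(\one,B_s)$ is freely generated by $\eta_s$.
\end{lem}

\begin{proof}
Write $B=B_s$. By (H1), for $i+j \ge 1$ the module $\Hom^\bullet(B^{\ot i},B^{\ot j})$ has graded rank $v_s(v_s+v_s^{-1})^{i+j-1}$. Its lowest piece is therefore a line, in degree $(2-i-j)L(s)$. Choose nonzero $\eta,\epsilon,\mu,\delta$ in the appropriate lines. The last claim of the lemma is then clear.

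Comparing characters gives $B \ot B \cong v_sB \oplus v_s^{-1}B$. Hence $\delta$ is a split monomorphism, $\delta\eta \ne 0$, and $\delta\eta$ is a nonzero multiple of the cup of (H3). Let $\cap$ be the corresponding cap. The morphism $(\cap \ot 1)(1 \ot \delta)$ is a multiple of $\mu$, and its composite with $1 \ot \eta$ is a nonzero scalar by the zigzag relation. So $\mu(1 \ot \eta)$ is a nonzero scalar. The same holds for $\mu(\eta \ot 1)$, and precomposing with $\eta$ shows that the two scalars agree. Rescale $\mu$ so that $\eta$ is a unit for it. Dually, rescale $\delta$ so that $\epsilon$ is a counit for it.

The associativity, coassociativity and Frobenius relations are equalities in the lowest piece of a morphism space. In each of them, attaching a unit or counit to a suitable strand turns both sides into $\mu$, or both sides into $\delta$. Since that piece is a line, the relations hold.
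\end{proof}

\subsection{Forgetting the grading}

Let $R_+ \subset R$ be the ideal of elements of positive degree. Let $\Cb$ be the ungraded category with the same objects as $\CC$ and with morphism spaces $\Hom^\bullet(B,B')/R_+\Hom^\bullet(B,B')$. These spaces are finite-dimensional.

\begin{lem} \label{lem:local}
In $\Cb$, the objects $B_w$ have local endomorphism rings and are pairwise non-isomorphic. Hence $\Cb$ is Krull-Schmidt, and setting $v^\gamma=1$ in $\ch$ identifies its split Grothendieck group with $\ZM W$.
\end{lem}

\begin{proof}
The algebra $E=\End_{\Cb}(B_w)$ is nonzero, graded and finite-dimensional, and $E^0$ is local. Homogeneous elements of nonzero degree are nilpotent. So the homogeneous non-units span an ideal, whose quotient is the residue division ring of $E^0$. This ideal is spanned by nilpotent elements, and hence is nilpotent by Wedderburn's theorem. Thus $E$ is local.

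If $B_x \cong B_y$ in $\Cb$, then some composite of homogeneous maps $B_x \to B_y \to B_x$ is invertible in $\Cb$. It has degree zero, and it lifts to a unit of the local ring $\End^0_\CC(B_x)$. So $B_x$ is a summand of a shift of $B_y$, and $x=y$.
\end{proof}

\subsection{Two colors} \label{subsec:twocolor}

For the rest of this section fix $s,t \in S$ with $L(s)>L(t)$ and $2<m_{st}<\infty$. Then $m=m_{st}$ is even, say $m=2k$. We must show that $\Bbbk$ has positive characteristic $p$ and that $k$ is a power of $p$.

Let $\TL$ be the Temperley-Lieb category over $\Bbbk$ in which a circle equals zero. Its objects are the integers $n \ge 0$. It is generated by cups and caps, subject to three kinds of relations: disjoint cups and caps may exchange heights, zigzags may be straightened, and circles vanish. Color the regions of each diagram alternately by $s$ and $t$, with $s$ on the far left.

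\begin{prop} \label{prop:sigma}
There is a $\Bbbk$-linear functor $\Sigma \colon \TL \to \Cb$ sending $n$ to the alternating product $B_sB_tB_s\cdots$ with $n+1$ factors.
\end{prop}

\begin{proof}
There is one tensor factor for each region. Let $\{u,u'\}=\{s,t\}$. We send a cup or a cap, whose outer region has color $u$, to
\[ (1 \ot \eta_{u'} \ot 1)\delta_u \colon B_u \to B_uB_{u'}B_u \qquad \text{or} \qquad \mu_u(1 \ot \epsilon_{u'} \ot 1) \colon B_uB_{u'}B_u \to B_u, \]
tensored with the identity on the other factors. Two disjoint cups or caps commute by the interchange law if they involve different factors, and by the relations of Lemma \ref{lem:frob} if they share a factor. The zigzag relations follow from the unit and counit relations.

A circle in a region of color $u$ is sent to
\[ \kappa_u = \mu_u(1 \ot \epsilon_{u'}\eta_{u'} \ot 1)\delta_u \in \End^\bullet(B_u), \]
which has degree $2L(u')-2L(u)$. The module $\End^\bullet(B_s)$ has graded rank $1+v_s^2$ and $\kappa_s$ has negative degree, so $\kappa_s=0$.

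The Frobenius relations and associativity give
\[ \kappa_t\mu_t = \mu_t(\kappa_t \ot 1) = \mu_t(1 \ot \kappa_t). \]
By Lemma \ref{lem:frob} there is $f \in R$, of degree $2L(s)-2L(t)>0$, such that $\kappa_t\eta_t = f \ot \eta_t = \eta_t \ot f$. Precomposing the displayed equalities with $\eta_t \ot 1$ and with $1 \ot \eta_t$, we obtain
\[ \kappa_t = f \ot 1_{B_t} = 1_{B_t} \ot f. \]
Moreover $\deg f<2L(s)$, so the graded rank of $\End^\bullet(B_s)$ shows that $1_{B_s} \ot f = f' \ot 1_{B_s}$ for some $f' \in R$. Precomposing with $\eta_s$ gives $f'=f$. Thus $f$ slides through both colors. Wherever $\kappa_t$ is placed in an alternating product, it equals the left action of $f \in R_+$, and this is zero in $\Cb$.
\end{proof}

\subsection{A positivity constraint}

The split Grothendieck ring of the Karoubi envelope $\TL^{\mathrm{Kar}}$ is $\ZM[X]$, where the object $n$ has class $X^n$ (see \cite[\S 6.4]{EWLoc}). By Lemma \ref{lem:local}, $\Sigma$ extends to $\TL^{\mathrm{Kar}}$. It induces the linear map
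\[ \sigma \colon \ZM[X] \to \ZM W_{s,t}, \qquad X^n \mapsto (1+s)(1+t)(1+s)\cdots \quad (n+1 \text{ factors}). \]
Here $W_{s,t}$ is the dihedral group generated by $s$ and $t$. Let $w_0$ be its longest element. By (H2), the classes $[B_w]$ for $w \in W_{s,t}$ form a basis of $\ZM W_{s,t}$.

\begin{lem} \label{lem:longest}
In $\ZM W_{s,t}$ we have $[B_{w_0}] = \sum_{w \in W_{s,t}} w$.
\end{lem}

\begin{proof}
Let $u \in \{s,t\}$, and write $(\ch B_{w_0})b_u = \sum_y h_y \ch B_y$. Each $h_y$ lies in $\NM[\Gamma]$ and is bar-invariant. Now $h_{w_0}$ is the coefficient of $H_{w_0}$ in the product, so it involves $v_u^{-1}$ by \eqref{eq:mult}. It therefore also involves $v_u$, and it specializes to at least $2$ at $v^\gamma=1$.

The augmentation of $\ZM W_{s,t}$ is positive on each $[B_y]$, and equals $2$ on $1+u$. This forces $[B_{w_0}](1+u) = 2[B_{w_0}]$. So $[B_{w_0}]$ is fixed by right multiplication by $s$ and $t$, and its coefficient of $w_0$ is $1$.
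\end{proof}

Define polynomials $U_n$ by $U_0=1$, $U_1=X$ and $XU_n = U_{n+1}+U_{n-1}$. Thus $U_n(2\cos\varphi) = \sin((n+1)\varphi)/\sin\varphi$. Put $\lambda = 2\cos(\pi/m)>0$. The next proof is an argument of Perron-Frobenius type.

\begin{prop} \label{prop:positive}
If an odd polynomial $g \in \ZM[X]$ is the class of an object of $\TL^{\mathrm{Kar}}$, then $g(\lambda) \ge 0$.
\end{prop}

\begin{proof}
Let $M = \RM W_{s,t}/\RM[B_{w_0}]$. It has a basis consisting of the $[B_w]$ with $w \ne w_0$. Let $M_+$ be the closed cone that they span, and let $\bar\sigma \colon \RM[X] \to M$ be induced by $\sigma$. Then $\bar\sigma$ sends the class of any object into $M_+$.

We have $\sigma(Xh) = \sigma(h)(1+t)$ if $h$ is even, and $\sigma(Xh)=\sigma(h)(1+s)$ if $h$ is odd. By induction on $n$,
\[ \sigma(U_n) = \sum_{y \le w_{n+1}} y \qquad (0 \le n \le m-1), \]
where $w_{n+1} = sts\cdots$ has length $n+1$. By Lemma \ref{lem:longest}, $\bar\sigma$ kills $U_{m-1}$, and hence all of its multiples. The images of $U_0,\dots,U_{m-2}$ are linearly independent. Thus $\bar\sigma$ embeds $A := \RM[X]/(U_{m-1})$ in $M$.

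The algebra $A$ consists of the functions on the points $2\cos(i\pi/m)$ with $0<i<m$. As $N \to \infty$, the elements $(X/\lambda)^{2N} \in A$ converge to the indicator function $\chi$ of $\{\lambda,-\lambda\}$. Both $gX^{2N}$ and $X^{2N+1}$ are classes of objects. Therefore $\bar\sigma(g\chi)$ and $\bar\sigma(X\chi)$ lie in $M_+$, and the second is nonzero by injectivity. Since $g$ is odd, we have $g\chi = \lambda^{-1}g(\lambda)X\chi$. Hence $g(\lambda) \ge 0$.
\end{proof}

\subsection{Odd Jones-Wenzl projectors}

We use two published facts. First, Webster proved that the Jones-Wenzl projector $JW_n$ exists when the quantum binomial coefficients ${n \brack i}$ are invertible for $0 \le i \le n$ \cite[Theorem A.2]{ELib}. Second, when $JW_n$ exists over $\Bbbk$, it lifts to the power series ring which deforms the circle values, and over the fraction field this lift is the generic projector \cite[\S 6.7]{EWLoc}.

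Over all three of these rings, the objects $n$ give a basis of the split Grothendieck group \cite[\S 6.4]{EWLoc}. The image of the generic projector has class $U_n$. So whenever $JW_n$ exists over $\Bbbk$, its image also has class $U_n$.

\begin{lem} \label{lem:JW}
Suppose that $\Bbbk$ has characteristic zero and $j \ge 1$, or that $\Bbbk$ has characteristic $p>0$ and $j=cp^r$ with $1 \le c \le p$. Then $U_{2j-1}$ is the class of an object of $\TL^{\mathrm{Kar}}$.
\end{lem}

\begin{proof}
At $[2]=0$, the quantum Lucas theorem gives
\[ {2j-1 \brack i} = \pm\binom{j-1}{\lfloor i/2 \rfloor}. \]
These integers are nonzero, which settles characteristic zero. In characteristic $p$, the base $p$ digits of $j-1$ are $c-1,p-1,\dots,p-1$. By Lucas' theorem, none of the binomial coefficients is divisible by $p$. In both cases $JW_{2j-1}$ exists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
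Sufficiency is Proposition \ref{prop:exists}. For necessity, keep the notation of this section. If $k<j<2k$ then
\[ U_{2j-1}(\lambda) = \frac{\sin(j\pi/k)}{\sin(\pi/m)} < 0. \]
By Proposition \ref{prop:positive}, no such $j$ can satisfy the hypothesis of Lemma \ref{lem:JW}.

In characteristic zero, $j=k+1$ gives a contradiction, as $k \ge 2$. In characteristic $p$, suppose that $p^r<k<p^{r+1}$ for some $r \ge 0$. Let $j$ be the least multiple of $p^r$ which exceeds $k$. Then $j \le p^{r+1}$ and $j \le k+p^r<2k$, again a contradiction. Hence $k$ is a power of $p$.
\end{proof}

\section{The positive basis} \label{sec:basis}

\begin{proof}[Proof of Corollary \ref{cor:positive}]
By taking tensor products of bases, we may assume that $W$ is irreducible. If $s$ and $t$ are not conjugate then $m_{st} \in \{2,4,6,\infty\}$, and the values $4$ and $6$ do not both occur. So the generic weight function satisfies \eqref{eq:cond} with $p=2$ or $p=3$. Put $d_w = \ch B_w$. The structure constants of this basis are graded multiplicities of summands in $B_x \ot B_y$, and the other claims follow from (H2) and (H3).
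\end{proof}

The Kazhdan-Lusztig basis changes as the ratios of the parameters vary. The basis of indecomposable objects does not.

\begin{prop}
Suppose that the generic weight function $L_0$ satisfies \eqref{eq:cond}. Then for every weight function $L$, the character of $B_w \in \HC_L$ is the specialization of the character of $B_w \in \HC_{L_0}$.
\end{prop}

\begin{proof}
The realization and the admissible maps do not depend on the weight function. Coarsening the grading therefore gives a functor $\HC_{L_0} \to \HC_L$, which commutes with each $N_x$. It suffices to show that $B_w$ stays indecomposable. If it did not, Nakayama's lemma would give a nontrivial idempotent in $\End^\bullet(B_w)/R_+\End^\bullet(B_w)$. This ring is local by Lemma \ref{lem:local}.
\end{proof}

\begin{ex} \label{ex:B2}
Let $m_{st}=4$, with generic parameters and $p=2$. By \eqref{eq:mult},
\[ b_sb_tb_s = H_{sts} + v_s(H_{st}+H_{ts}) + v_s^2H_t + v_t(v_s+v_s^{-1})(H_s+v_s). \]
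The Hom formula shows that the degree zero endomorphisms of $B_sB_tB_s$ are scalars. The same holds for $B_sB_t$, and with the colors exchanged. Hence
\[ d_{st}=b_sb_t, \qquad d_{ts}=b_tb_s, \qquad d_{sts}=b_sb_tb_s, \qquad d_{tst}=b_tb_sb_t. \]
If $L(s)>L(t)$, the Kazhdan-Lusztig basis element for $sts$ is
\[ d_{sts} - (v_sv_t^{-1}+v_s^{-1}v_t)\,d_s. \]
Its coefficient of $H_s$ is $v_sv_t - v_sv_t^{-1}$, so it is not the character of an object in any Hecke category.
\end{ex}

\end{document}
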